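\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}

\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}

\newcommand{\vf}{\vec{f}}
\newcommand{\vA}{\vec{A}}
\newcommand{\vw}{\vec{w}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{On the linear independence of $p$-adic odd zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every prime $p$ and all large odd $s$, we show that the $p$-adic zeta values
$\zeta_p(3),\zeta_p(5),\ldots,\zeta_p(s)$ span a $\Q$-vector space of dimension
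at least $c\,(s/\log s)^{2/3}$, and that at least $c\,s^{2/3}(\log s)^{-1/3}$
of them are irrational, where $c>0$ depends only on $p$.
This improves the bounds of Sprang and of Lai and Sprang,
which are of order $\log s$ and $(s/\log s)^{1/2}$, respectively.
The same estimates hold for $p$-adic Dirichlet $L$-values
and $p$-adic Hurwitz zeta values.
\end{abstract}

\section{Introduction}
For a prime $p$ and an integer $k\geq 2$, the $p$-adic zeta value of weight $k$
is given by the $p$-adic limit
\[\zeta_p(k)=\frac{1}{k-1}\lim_{r\to\infty}\frac{1}{p^r}
\sum_{\substack{0<a<p^r\\ p\nmid a}}\frac{1}{a^{k-1}}. \]
It is the value $L_p(k,\omega^{1-k})$ of a Kubota--Leopoldt $L$-function,
where $\omega$ is the Teichm\"uller character, and it vanishes for even $k$
(see \cite[Chapter 11]{Co}).

One expects that $1,\zeta_p(3),\zeta_p(5),\ldots$ are linearly independent
over $\Q$. The purpose of this paper is to establish the following two
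lower bounds in this direction:

\begin{theorem}\label{thm:main}
For any prime $p$, there is a constant $c>0$ such that
\begin{align}
\label{eq:main1}
&\dim_\Q\bigl(\Q+\Q\,\zeta_p(3)+\Q\,\zeta_p(5)+\cdots+\Q\,\zeta_p(s)\bigr)
\geq c\,\biggl(\frac{s}{\log s}\biggr)^{2/3}, \\
\label{eq:main2}
&\#\bigl\{k\in\{3,5,\ldots,s\}\bigm|\zeta_p(k)\notin\Q\bigr\}
\geq c\,\frac{s^{2/3}}{(\log s)^{1/3}}
\end{align}
for all sufficiently large odd integers $s$.
\end{theorem}

This falls short of the expected linear independence, and it does not decide
the irrationality of any individual value.
Section 2 contains a zero estimate, from which both inequalities are deduced
in Section 3. Before that, we compare them with earlier results.

\bigskip

Few individual values are known to be irrational.
Calegari \cite{Ca} treated $\zeta_2(3)$ and $\zeta_3(3)$ (see also \cite{Be}),
and Calegari, Dimitrov and Tang \cite{CDT} treated $\zeta_2(5)$
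(see also \cite{LSZ}).
For an arbitrary prime $p$, Sprang \cite{Sp} bounded the left hand side of
\eqref{eq:main1} from below by a constant multiple of $\log s$,
and Lai and Sprang \cite{LS} bounded that of \eqref{eq:main2}
by a constant multiple of $(s/\log s)^{1/2}$.
These are the best bounds that we know of in the literature.

For the real odd zeta values, the logarithmic bound for the dimension is due to
Ball and Rivoal \cite{BR}. Fischler \cite{F} raised it to
$0.21\,(s/\log s)^{1/2}$. The number of irrational values is studied in
\cite{FSZ}, \cite{LY} and, by means of Hankel determinants, in \cite{FLSZ}.
Thus \eqref{eq:main1} provides a $p$-adic counterpart of Fischler's theorem,
with the exponent $2/3$ in place of $1/2$.

Our argument applies to periodic coefficients as well.
Let $F\subset\C_p$ be a number field, $M$ a positive multiple of $p$,
and $\varphi\colon\Z\to F$ a function of period $M$ which vanishes on $p\Z$.
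For $k\geq 2$, we put
\[\zeta_p(k;\varphi)=\frac{1}{k-1}\lim_{r\to\infty}\frac{1}{Mp^r}
\sum_{0<a<Mp^r}\frac{\varphi(a)}{a^{k-1}}. \]

\begin{theorem}\label{thm:general}
Suppose that $\varphi$ is not identically zero. Put
\[V=F+\sum_{k=2}^s\Q\,\zeta_p(k;\varphi),\qquad \delta=\dim_\Q(V/F),\]
and let $m$ be the number of integers $k$ such that $2\leq k\leq s$ and
$\zeta_p(k;\varphi)\notin F$.
Then there are constants $c>0$ and $s_0$, depending only on $M$ and $[F:\Q]$,
such that
\[\delta\geq c\,\biggl(\frac{s}{\log s}\biggr)^{2/3}
\qquad\text{and}\qquad
m\geq c\,\frac{s^{2/3}}{(\log s)^{1/3}}\]
for all $s\geq s_0$.
\end{theorem}

Theorem \ref{thm:main} is the case in which $F=\Q$, $M=p$ and $\varphi$ is the
characteristic function of the integers prime to $p$.
We may also take for $\varphi$ the restriction of a Dirichlet character to these
integers, or the characteristic function of one residue class.
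Since $\dim_F FV\geq\delta/[F:\Q]$, we obtain the following,
in the notation of \cite[Chapter 11]{Co}:

\begin{corollary}\label{cor:L}
Let $F\subset\C_p$ be a number field, and let $(\xi_k)_{k\geq 2}$ be one of the
following sequences.
\begin{enumerate}
\item[\upshape (i)]
$\xi_k=L_p(k,\chi\omega^{1-k})$, where $\chi$ is a primitive Dirichlet character
with values in $F$.
\item[\upshape (ii)]
$\xi_k=(x/\langle x\rangle)^{1-k}\zeta_p(k,x)$, where $\zeta_p(k,x)$ is the
$p$-adic Hurwitz zeta value at a rational number $x$ with $|x|_p>1$
($|x|_2>2$ if $p=2$).
\end{enumerate}
Then there is a constant $c>0$ such that
$\dim_F(F+F\xi_2+\cdots+F\xi_s)\geq c\,(s/\log s)^{2/3}$ for all large $s$.
\end{corollary}

In case (i), the bound given in \cite{Sp} is again logarithmic.
In case (ii), Pad\'e approximation yields linear independence when $|x|_p$
is large in terms of $s$ (see Kawashima and Po\"els \cite{KP} and the references
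there), whereas here $x$ is fixed and $s$ grows.

\bigskip

Next, we describe the method and its sources.
As in \cite{Sp} and \cite{LS}, our linear forms are Volkenborn integrals of
rational functions. Two ideas come from \cite{F}: the rational functions are
produced by Siegel's lemma, and the denominators are estimated so that the
weight $s$ costs only a factor $\log s$ in the exponent.
Several dilations of the variable, together with numerators that vanish at
the points in between, were used in \cite{Z}, \cite{FSZ}, \cite{LY} and \cite{LS}
to eliminate unwanted zeta values.
Our zero estimate is an analogue for difference equations of
Shidlovskii's lemma \cite[Chapter 3]{Sh}.

The exponent $2/3$ arises as follows.
We give each of $\mu$ dilations its own unknown numerators, of degree about
$\mu n$. This provides about $\mu^2sn$ unknowns.
They are enough to force about $s$ Taylor coefficients at each of $n$ integers
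to lie in $F$, as soon as $\mu^2>\delta$.
The logarithmic height of the solution is then about $\mu^3n\log s$,
while the $p$-adic valuations of these coefficients can be made about $sn$.
The zero estimate shows that the coefficients are not all zero,
and hence $\mu^3\log s\gg s$.

\section{On the auxiliary functions}
This section introduces the functions used in the proof and bounds their
order of vanishing at the integers.
We keep the notation of Theorem \ref{thm:general}.
After multiplying $\varphi$ by a positive integer, we may assume that its values
lie in the ring of integers $\cO_F$.

For $g\in\Q_p(t)$ without poles in $\Z_p$, the Volkenborn integral is
\[\int_{\Z_p}g(t)\,dt=\lim_{r\to\infty}\frac{1}{p^r}\sum_{t=0}^{p^r-1}g(t). \]
We need three of its standard properties (see \cite[Chapter 5, \S5]{R}):
\begin{gather}
\label{eq:V1}
\int_{\Z_p}g(t+1)\,dt=\int_{\Z_p}g(t)\,dt+g'(0), \\
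\label{eq:V2}
\int_{\Z_p}\binom{t}{j}\,dt=\frac{(-1)^j}{j+1}, \\
\label{eq:V3}
\biggl|\int_{\Z_p}g(t)\,dt\biggr|_p
\leq p\,\max\biggl\{|g(0)|_p,\
\sup_{t\neq t'}\frac{|g(t)-g(t')|_p}{|t-t'|_p}\biggr\}.
\end{gather}
For $g\in\Q_p(y)$ without poles in $\Z_p^\times$, we set
\[\I(g)=\frac{1}{M}\sum_{\substack{0<a<M\\ p\nmid a}}
\varphi(a)\int_{\Z_p}g(a+Mt)\,dt. \]
Then $\I(y^{-k})=k\,\zeta_p(k+1;\varphi)$ for $k\geq 1$,
and $\I(\Q[y])\subset F$ by \eqref{eq:V2}.
Repeated use of \eqref{eq:V1} gives
\begin{equation}\label{eq:shift}
\I\bigl(g(y+z)\bigr)=\I(g)+\sum_{\substack{0<a<z\\ p\nmid a}}\varphi(a)\,g'(a)
\qquad (z=0,M,2M,\ldots).
\end{equation}
We write $g^{[i]}=g^{(i)}/i!$. For a polynomial $f$, we also put
$(T_af)(y)=(f(y)-f(a))/(y-a)$. Thus $f^{[j]}(a)=(T_a^jf)(a)$ and
\begin{equation}\label{eq:partial}
\frac{f(y)}{(y-a)^q}=\sum_{k=1}^q\frac{f^{[q-k]}(a)}{(y-a)^k}+(T_a^qf)(y).
\end{equation}

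Let $s\geq 4$ and $K=\lfloor s/2\rfloor$.
Fix integers $\mu\geq 1$ and $1\leq h\leq K$, and put
$\Lambda=\{1,\ldots,\mu\}\times\{1,\ldots,h\}$.
The degree of a vector of polynomials means the largest degree of its components.
To $\vf=(f_{e,q})\in\Q[y]^\Lambda$ we attach the function
\[G_{\vf}(x)=\sum_{(e,q)\in\Lambda}
\I\biggl(\frac{f_{e,q}(y)}{(y+eMx)^q}\biggr)\qquad (x\in\Z_p). \]
Since $p$ divides $M$, the binomial series can be integrated term by term,
by \eqref{eq:V3}. Hence $G_{\vf}$ is given by a power series convergent on $\Z_p$,
and
\begin{equation}\label{eq:Taylor}
G_{\vf}^{[i]}(x)=\sum_{(e,q)\in\Lambda}\binom{-q}{i}(eM)^i\,
\I\biggl(\frac{f_{e,q}(y)}{(y+eMx)^{q+i}}\biggr).
\end{equation}
If $i<K$, then $q+i\leq s-1$. Therefore \eqref{eq:shift} and \eqref{eq:partial}
show that
\begin{equation}\label{eq:inV}
G_{\vf}^{[i]}(l)\in V\qquad (0\leq i<K,\ l=0,1,2,\ldots).
\end{equation}

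Put $\Psi_{e,k}(x)=\I\bigl((y+eMx)^{-k}\bigr)$.
Applying \eqref{eq:partial} with $a=-eMx$, we get
\begin{equation}\label{eq:decomp}
G_{\vf}=\sum_{(e,k)\in\Lambda}A_{e,k}\Psi_{e,k}+B,\qquad
A_{e,k}(x)=\sum_{q=k}^hf_{e,q}^{[q-k]}(-eMx),
\end{equation}
where $B\in F[x]$ and $\deg B\leq\deg\vf$.
The map $\vf\mapsto\vA=(A_{e,k})$ is triangular, and it is a $\Q$-linear
bijection from $\Q[y]^\Lambda$ to $\Q[x]^\Lambda$ which preserves the degree.

For an integer $n\geq 0$, let
\[P_n(y)=\binom{y+\mu Mn}{\mu Mn}, \]
whose roots are $-1,-2,\ldots,-\mu Mn$.
We denote by $\M_n$ the set of $\vA\in\Q[x]^\Lambda$ for which the corresponding
$\vf$ satisfies the following two conditions:
\begin{enumerate}
\item[(a)] every $f_{e,q}$ is divisible by $P_n^2$ in $\Q[y]$;
\item[(b)] $G_{\vf}^{[i]}(l)\in F$ for $0\leq i<K$ and $0\leq l<n$.
\end{enumerate}
The $\Q$-subspace of $\M_n$ consisting of the elements of degree at most $D$
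is denoted by $\M_n(D)$.

\begin{lemma}\label{lem:module}
Let $0\leq j\leq n$.
\begin{enumerate}
\item[\upshape (i)]
$\M_n$ is a $\Q[x]$-submodule of $\M_0=\Q[x]^\Lambda$.
It is contained in $\M_{n-j}$, with $\Q$-codimension at most
$j(2\mu^2hM+\delta K)$.
\item[\upshape (ii)]
Let $\vA\in\M_n(D)$ correspond to $\vf$. Then $\vA(x+j)\in\M_{n-j}$, and
\[G_{\vf}(x+j)=\sum_{(e,k)\in\Lambda}A_{e,k}(x+j)\Psi_{e,k}(x)+B_j(x)\]
for a polynomial $B_j\in F[x]$ of degree at most $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The $A_{e,k}$ are the coefficients of the principal part of
$\sum_qf_{e,q}(y)(y+eMx)^{-q}$ at $y=-eMx$.
As $eMx=(y+eMx)-y$, the vector $x\vA$ corresponds to the polynomials
\[\frac{f_{e,q+1}(y)-yf_{e,q}(y)}{eM}\qquad(\text{with }f_{e,h+1}=0). \]
So multiplication by $x$ preserves (a).
It also preserves (b), because by \eqref{eq:decomp} the function attached to
$x\vA$ differs from $xG_{\vf}$ by an element of $F[x]$.
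In passing from $n-j$ to $n$, condition (a) adds $2\mu Mj$ linear equations
for each of the $\mu h$ components, and (b) adds $\delta Kj$ linear equations
by \eqref{eq:inV}.

(ii) Apply \eqref{eq:shift} with $z=eMj$ to $g(y)=f_{e,q}(y-eMj)(y+eMx)^{-q}$.
By (a), this function has a zero of order at least $2$ at every integer
$a$ with $0<a<eMj$ and $p\nmid a$, so the finite sum in \eqref{eq:shift} vanishes.
Hence $G_{\vf}(x+j)$ is the function attached to the polynomials
$f_{e,q}(y-eMj)$. These are divisible by $P_{n-j}^2$ and correspond to
$\vA(x+j)$. Both assertions now follow from (b) and \eqref{eq:decomp}.
\end{proof}

The next proposition says that a single function with many zeros forces the
space $\M_n(D)$ to be large.

\begin{proposition}\label{prop:zero}
Let $n>\mu h$, and let $\vA\in\M_n(D)$ be non-zero and correspond to $\vf$.
If $G_{\vf}^{[i]}(l)=0$ for $0\leq i<K$ and $0\leq l<n$, then
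\begin{equation}\label{eq:zero}
\dim_\Q\M_n(D)\geq Kn-D-C_0,
\end{equation}
where $C_0=\mu h(K+2\mu^2hM+\delta K)$.
\end{proposition}

\begin{proof}
Write $G=G_{\vf}$ and
\[\vA=a_1(x)\vw_1+\cdots+a_r(x)\vw_r, \]
where $\vw_1,\ldots,\vw_r\in\Q^\Lambda$ and $a_1,\ldots,a_r\in\Q[x]$ are both
linearly independent over $\Q$. Then $1\leq r\leq\mu h$ and $\deg a_\nu\leq D$.
Let $\Phi_\nu$ be the linear combination of the $\Psi_{e,k}$ with coefficient
vector $\vw_\nu$. By Lemma \ref{lem:module} (ii), we have
\begin{equation}\label{eq:rows}
G(x+j)=\sum_{\nu=1}^ra_\nu(x+j)\Phi_\nu(x)+B_j(x)\qquad(0\leq j\leq r).
\end{equation}
We note that
\begin{equation}\label{eq:Casorati}
\det\bigl(a_\nu(x+j)\bigr)_{0\leq j<r,\ 1\leq\nu\leq r}\neq 0.
\end{equation}
Indeed, column operations over $\Q$ make the degrees of the $a_\nu$ distinct,
and row operations replace the shifts by iterated differences.
The leading coefficient is then a non-zero multiple of the Vandermonde
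determinant of these degrees.

Consider the polynomial
\[\Omega(x)=\det\begin{pmatrix}
a_1(x)&\cdots&a_r(x)&B_0(x)\\
\vdots&&\vdots&\vdots\\
a_1(x+r)&\cdots&a_r(x+r)&B_r(x)
\end{pmatrix}\in F[x], \]
whose degree is at most $(r+1)D$.

We first show that $\Omega\neq 0$. Otherwise, by \eqref{eq:Casorati}, there are
$R_1,\ldots,R_r\in F(x)$ such that $B_j(x)=\sum_\nu a_\nu(x+j)R_\nu(x)$ for
$0\leq j\leq r$. With $Y_\nu=\Phi_\nu+R_\nu$, the identity \eqref{eq:rows} becomes
$G(x+j)=\sum_\nu a_\nu(x+j)Y_\nu(x)$.
Comparing this with the same identity for $(x+1,j-1)$, we find
\[\sum_{\nu=1}^ra_\nu(x+j)\bigl(Y_\nu(x+1)-Y_\nu(x)\bigr)=0
\qquad(1\leq j\leq r)\]
for all but finitely many $x\in\Z_p$.
By \eqref{eq:Casorati}, it follows that
\begin{equation}\label{eq:summable}
\Phi_1(x+1)-\Phi_1(x)=R_1(x)-R_1(x+1).
\end{equation}
On the other hand, if $\vw_1=(w_{e,k})$, then \eqref{eq:shift} shows that the
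left hand side is the rational function
\[S(x)=-\sum_{(e,k)\in\Lambda}k\,w_{e,k}
\sum_{0<a<eM}\frac{\varphi(a)}{(a+eMx)^{k+1}}. \]
All poles of $S$ are rational numbers in the open interval $(-1,0)$.
Let $e_0$ be the largest $e$ for which some $w_{e,k}$ is non-zero, and $a_0$
the least positive integer with $\varphi(a_0)\neq 0$.
Then $x_0=-a_0/(e_0M)$ is a pole of $S$, since only the terms with
$(e,a)=(e_0,a_0)$ contribute to it, and these have distinct orders.
By \eqref{eq:summable}, $R_1$ has a pole in $x_0+\Z$.
If $x_1$ and $x_2$ are its largest and smallest poles in this set, then
$x_1$ and $x_2-1$ are both poles of $S$. This is impossible, as they differ by
at least $1$. Hence $\Omega\neq 0$.

Now we count the zeros of $\Omega$. Put
\[\cN=\bigl\{(b_1,\ldots,b_r)\in\Q[x]^r\bigm|
b_1\vw_1+\cdots+b_r\vw_r\in\M_{n-r}\bigr\}. \]
By Lemma \ref{lem:module} (i), this is a submodule of $\Q[x]^r$ of finite
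$\Q$-codimension $\gamma$. It is therefore free of rank $r$, and the determinant
$\Pi\in\Q[x]$ of a basis has degree $\gamma$.
By Lemma \ref{lem:module}, the vectors $(a_1(x+j),\ldots,a_r(x+j))$ belong to $\cN$
for $0\leq j\leq r$. So $\Pi$ divides the cofactor $\Omega_j$ of each entry $B_j$
in the above matrix. Using \eqref{eq:rows}, we obtain
\[\frac{\Omega(x)}{\Pi(x)}=\sum_{j=0}^r\frac{\Omega_j(x)}{\Pi(x)}B_j(x)
=\sum_{j=0}^r\frac{\Omega_j(x)}{\Pi(x)}G(x+j). \]
Thus $\Omega/\Pi$ is a non-zero polynomial which vanishes to order at least $K$ at
$0,1,\ldots,n-r-1$, and consequently
\[\gamma+K(n-r)\leq(r+1)D. \]
The elements of $\cN$ of degree at most $D$ form a space of dimension at least
$r(D+1)-\gamma$. Hence
\[\dim_\Q\M_{n-r}(D)\geq r(D+1)-\gamma\geq K(n-r)-D, \]
and \eqref{eq:zero} follows from Lemma \ref{lem:module} (i) and $r\leq\mu h$.
\end{proof}

\section{On the inequalities \eqref{eq:main1} and \eqref{eq:main2}}
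Here we prove an inequality for arbitrary $\mu$ and $h$.
The two bounds of Theorem \ref{thm:general}, and hence
\eqref{eq:main1} and \eqref{eq:main2}, correspond to two choices of these
parameters.

Put $N=\mu Mn$ and $\kappa=[F:\Q]$.
For $D\geq 2N$, the vectors $\vf$ of degree at most $D$ which satisfy (a)
form a $\Q$-vector space of dimension
\[U(D)=\mu h(D-2N+1). \]
It has a basis consisting of the vectors with a single non-zero component,
equal to
\begin{equation}\label{eq:basis}
P_n(y)^2\binom{y}{j}\qquad(0\leq j\leq D-2N).
\end{equation}
We call these the basic vectors.
Let $\varrho(D)=U(D)-\dim_\Q\M_n(D)$ be the rank of condition (b) on this space.

The inequality in question is the following:

\begin{theorem}\label{thm:key}
Let $D$ be the least integer such that $\dim_\Q\M_n(D)\geq Kn/2$.
If $n$ is sufficiently large in terms of $\varphi$, $F$, $s$, $\mu$ and $h$, then
\begin{equation}\label{eq:key}
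(Kn)^2\leq C\,\bigl(\varrho(D)+Kn\bigr)\,D\log s,
\end{equation}
where $C$ depends only on $M$ and $\kappa$.
\end{theorem}

Such a $D$ exists because $\M_n$ has finite codimension, and $D\geq 2N$ by (a).

We begin with the arithmetic estimates.
Let $\mathcal{P}_D$ be the group of polynomials in $\Q[y]$ of degree at most $D$
which map $\Z$ to $\Z$. It contains the polynomials \eqref{eq:basis}. Put
\[d_D=\operatorname{lcm}(1,\ldots,D),\qquad \Delta_D=\gcd(D!,\,d_D^{\,s}). \]
The following lemma plays the role of the denominator estimate in
\cite[\S3]{F}.

\begin{lemma}\label{lem:denominator}
For $f\in\mathcal{P}_D$, $a\in\Z$ and $0\leq q\leq s$, we have
\[d_D\,T_af\in\mathcal{P}_D\qquad\text{and}\qquad
\Delta_D\,T_a^qf\in\mathcal{P}_D. \]
Moreover, $\log\Delta_D\leq D(\log s+O(1))$ with an absolute implied constant,
if $D$ is large in terms of $s$.
\end{lemma}

\begin{proof}
The group $\mathcal{P}_D$ is generated by $\binom{y-a}{j}$ for $0\leq j\leq D$, and
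\[T_a\binom{y-a}{j}=\frac{1}{j}\binom{y-a-1}{j-1}\qquad(j\geq 1). \]
Hence $d_D^{\,q}\,T_a^qf\in\mathcal{P}_D$.
Since $D!\,f\in\Z[y]$ and $T_a$ preserves $\Z[y]$, we also have
$D!\,T_a^qf\in\mathcal{P}_D$. This proves the first assertion.

The exponent of a prime $\ell$ in $\Delta_D$ is at most $s\log D/\log\ell$,
and also at most $D/(\ell-1)$. Therefore
\[\log\Delta_D\leq s\,\pi(D/s)\log D+D\sum_{D/s<\ell\leq D}\frac{\log\ell}{\ell-1}. \]
By the estimates of Chebyshev and Mertens, the first term is $O(D)$ for
$D\geq s^2$, and the second is $D(\log s+O(1))$.
\end{proof}

Choose $\theta_1,\ldots,\theta_\delta$ such that
$V=F\oplus\Q\theta_1\oplus\cdots\oplus\Q\theta_\delta$,
and a positive integer $J$ such that
\begin{equation}\label{eq:J}
J\,\I(y^{-k})\in\cO_F+\Z\theta_1+\cdots+\Z\theta_\delta\qquad(1\leq k\leq s-1).
\end{equation}
These choices do not depend on $n$.
Let $\cO$ be the valuation ring of the closure of $F$ in $\C_p$, and put
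\[\Theta=JpM\,d_{D+1}\Delta_D. \]

\begin{lemma}\label{lem:size}
There is a constant $C_1\geq 1$, depending only on $M$, such that the following
holds for all sufficiently large $n$, all $D\geq 2N$ and all basic vectors $\vf$.
\begin{enumerate}
\item[\upshape (i)]
$\Theta\,G_{\vf}^{[i]}(0)\in p^i\cO$ for all $i\geq 0$.
\item[\upshape (ii)]
For $0\leq i<K$ and $0\leq l<n$, we have
\[\Theta\,G_{\vf}^{[i]}(l)=\beta_0+\beta_1\theta_1+\cdots+\beta_\delta\theta_\delta\]
with $\beta_0\in\cO_F$ and $\beta_1,\ldots,\beta_\delta\in\Z$.
Under every embedding of $F$ into $\C$, all the $\beta_\nu$ have absolute value
at most $H=s^{C_1D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be the non-zero component of $\vf$.

(i) On $\Z_p$ we have $|f|_p\leq 1$ and, by Lemma \ref{lem:denominator} and
continuity, $|f(y)-f(y')|_p\leq|d_D|_p^{-1}|y-y'|_p$.
The same bounds hold for $f(y)y^{-q}$ on $\Z_p^\times$, for any $q\geq 1$.
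Thus $pMd_D\,\I(f(y)y^{-q})\in\cO$ by \eqref{eq:V3},
and (i) follows from \eqref{eq:Taylor}.

(ii) Let $z$ be a multiple of $M$ with $0\leq z\leq N$, and let $1\leq q\leq s-1$.
We apply \eqref{eq:shift} to $g(y)=f(y-z)y^{-q}$.
The finite sum vanishes because $P_n^2$ divides $f$, so that \eqref{eq:partial}
gives
\begin{equation}\label{eq:form}
\I\biggl(\frac{f(y)}{(y+z)^q}\biggr)
=\sum_{k=1}^q(T_{-z}^{q-k}f)(-z)\,\I(y^{-k})+\I\bigl((T_{-z}^qf)(y-z)\bigr).
\end{equation}
By Lemma \ref{lem:denominator}, the coefficients of $\I(y^{-k})$ lie in
$\Delta_D^{-1}\Z$. By the same lemma and \eqref{eq:V2}, the last term lies in
$(Md_{D+1}\Delta_D)^{-1}\cO_F$.
In view of \eqref{eq:Taylor} and \eqref{eq:J}, this proves the integrality of
the $\beta_\nu$.

To bound them, put $\lambda=M(D+1)+1$.
On the circle $|w|=\lambda$ in $\C$, the polynomial \eqref{eq:basis} satisfies
\[|f(w)|\leq\binom{\lambda+N}{N}^2\binom{\lambda+j}{j}\leq 2^{3\lambda+D}. \]
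For $|y|\leq\lambda-1$ and any $u\geq 0$, we therefore have
\[\bigl|(T_{-z}^uf)(y)\bigr|
=\biggl|\frac{1}{2\pi\sqrt{-1}}\oint_{|w|=\lambda}
\frac{f(w)\,dw}{(w+z)^u(w-y)}\biggr|\leq\lambda\,2^{3\lambda+D}. \]
Moreover, for $g\in\Q[t]$ of degree at most $D$, Newton's interpolation formula
and \eqref{eq:V2} show that the rational number $\int_{\Z_p}g(t)\,dt$ has
absolute value at most $2^{D+1}\max\{|g(0)|,\ldots,|g(D)|\}$.
Hence the coefficients in \eqref{eq:form}, including all conjugates of the last
term, are at most $e^{O(MD)}$ times a number independent of $n$ and $D$.
The factors $\binom{-q}{i}(eM)^i$ in \eqref{eq:Taylor}, the integer $J$ and the
coordinates of the numbers \eqref{eq:J} are also independent of $n$ and $D$.
Since $D\geq 2N$ tends to infinity with $n$ and $\log d_{D+1}=O(D)$,
the bound follows from Lemma \ref{lem:denominator}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
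We take $C=80\kappa^3C_1$. If $D\geq Kn/4$, then \eqref{eq:key} is clear,
so we assume that $D<Kn/4$.
Write $U=U(D)$, $\varrho=\varrho(D)$ and $\sigma=U-\varrho=\dim_\Q\M_n(D)$.
Raising the degree by one raises the dimension by at most $\mu h$,
so the minimality of $D$ gives
\begin{equation}\label{eq:sigma}
\frac{Kn}{2}\leq\sigma<\frac{Kn}{2}+\mu h.
\end{equation}

By Lemma \ref{lem:size} (ii), condition (b) is equivalent to the vanishing of
$\varrho$ linear forms in the coordinates of $\vf$ with respect to the basic
vectors, whose coefficients are integers of absolute value at most $H$. Put
\[\tau=\biggl\lfloor\frac{Kn}{4\kappa^2}\biggr\rfloor,\qquad
X=\Bigl\lfloor\bigl((UH)^\varrho p^{\kappa\tau^2}\bigr)^{1/\sigma}\Bigr\rfloor. \]
To each of the $(X+1)^U$ vectors $\vf$ with coordinates in $\{0,\ldots,X\}$,
we assign the values of these $\varrho$ forms and the classes of
$\Theta\,G_{\vf}^{[i]}(0)$ in $\cO/p^\tau\cO$ for $0\leq i<\tau$.
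The number of possible outcomes is at most
\[\bigl(UH(X+1)\bigr)^\varrho\,p^{\kappa\tau^2}<(X+1)^U. \]
Subtracting two vectors with the same outcome, we obtain a non-zero $\vf$,
with integer coordinates of absolute value at most $X$, which satisfies (b) and
$\Theta\,G_{\vf}^{[i]}(0)\in p^\tau\cO$ for $i<\tau$.
By Lemma \ref{lem:size} (i), the latter holds for $i\geq\tau$ as well.
Hence all Taylor coefficients of $\Theta\,G_{\vf}$ at any integer lie in $p^\tau\cO$.

Suppose that $G_{\vf}^{[i]}(l)=0$ for $0\leq i<K$ and $0\leq l<n$.
Then Proposition \ref{prop:zero} gives $\sigma\geq\frac34Kn-C_0$,
which contradicts \eqref{eq:sigma} for large $n$.
So some number $\alpha=\Theta\,G_{\vf}^{[i]}(l)$ in this range is non-zero.
By (b) and Lemma \ref{lem:size} (ii), it belongs to $\cO_F$, and its conjugates
have absolute value at most $UHX$.
Its norm to $\Q$ is a non-zero integer divisible by $p^\tau$. Therefore
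\begin{align*}
\tau\log p&\leq\kappa\log(UH)+\kappa\log X\\
&\leq\kappa\biggl(1+\frac{2\varrho}{Kn}\biggr)\log(UH)
+\frac{2\kappa^2\tau^2}{Kn}\log p.
\end{align*}
By the choice of $\tau$, the last term is at most $\frac12\tau\log p$.
For large $n$ we have $\tau\log p\geq Kn/(10\kappa^2)$ and, since
$U\leq\mu h(D+1)$, also $\log(UH)\leq 2C_1D\log s$. We conclude that
\[\frac{Kn}{10\kappa^2}\leq 8\kappa C_1\,\frac{\varrho+Kn}{Kn}\,D\log s, \]
which is \eqref{eq:key}.
\end{proof}

\bigskip
It remains to choose $\mu$ and $h$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Throughout, $n$ is sufficiently large and $D$ is as in Theorem \ref{thm:key}.

For the bound on $\delta$, we take
\[h=K,\qquad\mu=\bigl\lceil\sqrt{\delta+1}\,\bigr\rceil. \]
By \eqref{eq:inV}, we have $\varrho(D')\leq\delta Kn$ for every $D'\geq 2N$.
In particular,
\[\dim_\Q\M_n(2N+\mu n)\geq\mu^2Kn-\delta Kn\geq Kn. \]
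Thus $D\leq 2N+\mu n\leq 3M\mu n$ and $\varrho(D)+Kn\leq\mu^2Kn$,
and \eqref{eq:key} yields
\[K\leq 3CM\,\mu^3\log s. \]
Since $K=\lfloor s/2\rfloor$ and $\delta\geq(\mu-1)^2$, this proves the first
inequality.

For the bound on $m$, we take
\[h=1,\qquad\mu=\max\bigl\{2m,\bigl\lceil\sqrt{K}\,\bigr\rceil\bigr\}. \]
For $k\geq 1$, put
\[E_k(x)=\sum_{e=1}^\mu(-eM)^{k-1}f_{e,1}(-eMx). \]
From \eqref{eq:Taylor}, \eqref{eq:shift} and \eqref{eq:partial}, we have
\[G_{\vf}^{[i]}(l)\equiv\sum_{k=1}^{i+1}E_k^{[i+1-k]}(l)\,\I(y^{-k})\pmod{F}. \]
So (b) holds whenever $E_k=0$ for each of the $m$ integers $k\leq s-1$ with
$\I(y^{-k})\notin F$. This shows that $\varrho(D')\leq m(D'+1)$ for every
$D'\geq 2N$. In particular,
\[\dim_\Q\M_n(6N)\geq\mu(4N+1)-\frac{\mu}{2}(6N+1)\geq\mu N\geq Kn. \]
Thus $D\leq 6M\mu n$ and $\varrho(D)+Kn\leq\mu D+\mu^2n\leq 7M\mu^2n$,
and \eqref{eq:key} yields
\[K^2\leq 42CM^2\mu^3\log s. \]
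When $s$ is large in terms of $C$ and $M$, this forces
$\mu>\lceil\sqrt{K}\,\rceil$. Then $\mu=2m$, and the second inequality follows.
\end{proof}

\begin{remark}
The linear relations among the numbers $\zeta_p(k;\varphi)$ may have arbitrarily
large coefficients. They enter the proof only through \eqref{eq:J}, and so affect
only how large $n$ has to be. This is why $c$ and $s_0$ can be computed
from $M$ and $[F:\Q]$ alone.
\end{remark}

\end{document}
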